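\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\M}{\mathcal M}
\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\g}{\mathfrak g}
\newcommand{\W}{\mathcal W}
\newcommand{\V}{\mathcal V}
\newcommand{\G}{\mathcal G}
\newcommand{\E}{\mathcal E}
\newcommand{\x}{\mathbf x}
\newcommand{\y}{\mathbf y}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\Pic}{Pic}

\begin{document}
\title{Brill--Noether loci of every rank in codimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\rho(g,r,d)=-2$. We prove that the locus of curves of genus $g$ carrying a $\g^r_d$ is irreducible, and we determine every coefficient of the class of its closure in the Chow group of $\Mb_g$. For $r\geq2$, the strata of two components meeting twice appear with an arithmetic term which is absent for pencils.
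\end{abstract}
\maketitle

Let $\M^r_{g,d}\subset\M_g$ be the locus of curves carrying a $\g^r_d$, and let $\rho=g-(r+1)(g-d+r)$. For $\rho=-1$, Eisenbud and Harris proved that this locus is irreducible, and that the class of its closure is a multiple of a class depending only on $g$ (\cite{EH87,EH89}).

For $\rho=-2$ the locus has pure codimension two (\cite{EH89,St}). Tarasca computed the class of its closure for $r=1$ by means of admissible covers (\cite{T}). In higher rank, Farkas and Tarasca evaluated it on two test surfaces, and found that the two classes in genus $10$ are not proportional (\cite{FT}). Irreducibility is classical for $r=1$ and is due to Choi and Kim for $r=2$ (\cite{CK}). It can fail for more negative $\rho$ (\cite{HT}).

Here we prove irreducibility and compute the full class for every $r$. The main difficulty lies in the classes $\theta_i$ of curves with two components, of genera $i$ and $g-1-i$, meeting twice. These are detected by a family of elliptic bridges between two fixed curves. For pencils that family misses the locus. In higher rank it meets the locus in modular curves, which pass through a curve that is not tree-like. We compute this excess intersection using Abel's theorem and the non-existence of affine connections in genus at least two. For irreducibility we follow the strategy of \cite{EH89} (see also \cite{Ed93}): test surfaces force each component to contain one fixed boundary locus, where monodromy applies.

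The first case with $r>1$ is that of plane sextics of genus $7$.

\begin{thm}
Up to classes supported on $\Delta_1\cup\Delta_2\cup\Delta_3$,
\[
\big[\Mb^2_{7,6}\big]=-\tfrac{17}2\lambda^2+\tfrac72\kappa_2+\lambda\delta_0+\tfrac12\delta_0^2-\delta_{00}-5\theta_1-3\theta_2-2\theta_3 .
\]
\end{thm}

In general put $a=r+1$ and $b=g-d+r$, so that $ab=g+2$. By Serre duality we may assume $2\leq a\leq b$. We also assume $g\geq6$, which excludes only the hyperelliptic locus in genus $4$, treated in \cite{FP}. Let $e=1$ if $a<b$, and $e=2$ if $a=b$.

Let $R$ be the rectangle with $a$ rows and $b$ columns. Write $f^\mu$ for the number of standard tableaux of shape $\mu$, and $\nu^\vee_l=b-\nu_{a+1-l}$ for the complement of $\nu$ in $R$. Set
\begin{gather*}
A=\frac{f^R\,(g+2)(a^2-1)(b^2-1)}{192\,(g+1)g(g-1)(g-3)(g-5)},\qquad
B=\frac{(a^2-4)(b^2-4)}{3(g^2-4)(g-4)}\,A,\\
\Gamma_i=\sum_{\substack{\mu\subset\nu^\vee\\ |\mu|=i,\ |\nu|=g-1-i}}f^\mu f^\nu\big(\gcd(\nu^\vee/\mu)^2-1\big).
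\end{gather*}
Here $\mu,\nu\subset R$, the shape $\nu^\vee/\mu$ has three boxes, and $\gcd(\nu^\vee/\mu)$ is the greatest common divisor of the differences of their contents (column minus row).

\begin{thm}\label{intro}
The locus $\M^r_{g,d}$ is irreducible, and in $A^2(\Mb_g)$
\begin{align*}
e\big[\Mb^r_{g,d}\big]={}&A\big[6(3g^2+6g+20)\lambda^2-g(g+10)\kappa_2+\cdots\big]\\
&+B\big[18(g^3-6g^2-152g-440)\lambda^2+3g(g+2)(g+16)\kappa_2+\cdots\big]\\
&-\frac1{12}\sum_{i=1}^{\lfloor(g-1)/2\rfloor}\Gamma_i\,\theta_i ,
\end{align*}
where the two classes in square brackets depend only on $g$.
\end{thm}

All coefficients are listed in Theorem \ref{main}. For $r=1$ we have $B=\Gamma_i=0$, and what remains is the class computed in \cite{T}. Because of the terms $\Gamma_i$, any three of the classes in a given genus are linearly independent (Corollary \ref{indep}). In \S\ref{checks} we compare the formula with known results. We work over $\mathbb C$, with stack classes and rational coefficients.

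\setcounter{tocdepth}{1}
\tableofcontents

\section{Generators for $R^2(\Mb_g)$}

As in \cite[\S1]{T}, $\delta_{00}$ is the class of irreducible binodal curves, and $\delta_{ij}$, for $1\leq i\leq j$ and $i+j<g$, is the class of three-component chains with ends of genera $i,j$. Let $\xi_h\colon\Mb_{h,1}\times\Mb_{g-h,1}\to\Mb_g$ be the gluing map, and put
\[
\tau=2\delta_{00}-\delta_0^2,\qquad \eta_h=\xi_{h*}(1\otimes\psi-\psi\otimes1)=-\eta_{g-h}.
\]
The \emph{mixed parts} of a codimension-two class are the K\"unneth components in $H^2\otimes H^2$ of its pull-backs under the maps $\xi_h$.

On $\Mb_{h,1}$, let $\beta_k$ be the divisor of curves with an unmarked tail of genus $k$ if $k<h$. Put $\beta_h=-\psi$, and $\beta_k=0$ for $k>h$. Define
\[
\W_h=-\lambda-\sum_k\binom{k+1}2\beta_k,\qquad \V_h=10\lambda-\delta_0+2\sum_kk(k-2)\beta_k .
\]
The first is the Weierstrass divisor, and $(h+1)\V_h+4(h-2)\W_h$ is six times the Brill--Noether divisor class of \cite{EH87}. One has $\W_1=\V_1=\V_2=0$, and $\W_3+\V_3$ is the hyperelliptic divisor. With formal variables $\x,\y$ we write
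\begin{gather*}
\Phi_h=\x\W_h+\y\V_h=\Lambda+\sum_k\phi(k)\beta_k,\qquad \Lambda=(10\y-\x)\lambda-\y\delta_0,\\
\phi(k)=-\tbinom{k+1}2\x+2k(k-2)\y,\qquad \varphi=-\tfrac{g+1}2\,\x+2(g-2)\y .
\end{gather*}
Note that $\phi(g-h)-\phi(h)=(g-2h)\varphi$. The map $\Mb_{k,1}\to\Mb_{h,1}$ attaching a fixed two-pointed curve pulls $\Phi_h$ back to $\Phi_k$.

A \emph{bracket} $\br{\ }$ is a linear form on the span of $\x^2,\x\y,\y^2$. Given a bracket and numbers $P$, $c_i$, $U(0),\dots,U(g-1)$ such that
\begin{equation}\label{sym}
U(h)+U(g-h)=\tfrac12(g-2h)^2\br{\varphi^2}\qquad(0<h<g),
\end{equation}
we consider the class
\begin{multline}\label{class}
\tfrac12\br{\Lambda^2}+U(0)\kappa_2+P\tau+\sum_{i\leq j}\br{\phi(i)\phi(j)}\delta_{ij}+\sum_{i=1}^{\lfloor(g-1)/2\rfloor}c_i\theta_i\\
+\sum_{h=1}^{g-1}\xi_{h*}\Big(1\otimes\Big[\br{\phi(h)\Lambda}+\big(U(h)-\tfrac12\br{\phi(h)^2}\big)\psi\Big]\Big).
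\end{multline}

\begin{prop}\label{shape}
Suppose that a class in $A^2(\Mb_g)$ restricts on $\M_g$ to a combination of $\lambda^2$ and $\kappa_2$, and that its mixed parts are $\br{\Phi_h\otimes\Phi_{g-h}}$. Then it has the form \eqref{class}.
\end{prop}

\begin{proof}
Give the symbols $\beta_k,\delta_0,\lambda$ the weights $k,2,3$. Those of weight at most $h$ form a basis of $\Pic(\Mb_{h,1})$ (\cite{AC87}). For two symbols $u,v$, let $[u,v]=uv$ if both are among $\lambda,\delta_0$, and let $[\beta_k,v]=\xi_{k*}(1\otimes v)$. This is symmetric, except that $[\beta_k,\beta_{g-k}]$ and $[\beta_{g-k},\beta_k]$ differ by $\pm\eta_k$. The mixed parts of $[u,v]$ are $u\otimes v+v\otimes u$. Those of $\kappa_2,\tau,\eta_h,\theta_i$ vanish. Hence \eqref{class} has the required mixed parts; condition \eqref{sym} accounts for the coefficient of $\psi\otimes\psi$.

By excision and the description of the Picard groups of the boundary divisors, the given class is a combination of $\kappa_2,\tau,\eta_h,\theta_i$ and of the $[u,v]$ of total weight at most $g$. The mixed parts of these $[u,v]$ are independent. Indeed, the values $3\leq h\leq g-3$ detect all pairs not involving $\beta_{g-2}$ or $\beta_{g-1}$, and then $h=2$ and $h=1$ detect the others. So the class differs from any one class \eqref{class} by a combination of $\kappa_2,\tau,\eta_h,\theta_i$. This only changes $U,P,c_i$, and preserves \eqref{sym}.
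\end{proof}

The following form of \eqref{class} is easier to evaluate. In a family of curves, choose one side of each separating node as its \emph{tail}, so that any two tails are nested or disjoint. Let $\xi_h$ now refer to the nodes with tail of genus $h$, the tail being the first factor, and put $\Phi=\Lambda+\sum\phi(h)\xi_{h*}1$. Expanding $\Phi^2$ and using \eqref{sym}, one sees that \eqref{class} restricts to
\begin{equation}\label{root}
\tfrac12\br{\Phi^2}+\sum_h\Big[(g-2h)\,\xi_{h*}\big(\br{\varphi\Phi_h}\otimes1\big)+U(h)\eta_h\Big]+U(0)\kappa_2+P\tau+\sum c_i\theta_i .
\end{equation}

\section{Limit linear series}

Let $l$ be a $\g^r_d$ on a pointed curve $(C,p)$ of genus $h$, with ramification $\alpha_0\leq\dots\leq\alpha_r$ at $p$. Its \emph{type} is the non-increasing sequence $\mu_k=h-d+r+\alpha_{a-k}$, $1\leq k\leq a$. The adjusted Brill--Noether number is $\rho(l,p)=h-|\mu|$. We use the following results.

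\begin{enumerate}
\item[(L1)] A tree-like curve in $\Mb^r_{g,d}$ carries a generalized limit $\g^r_d$. The adjusted numbers of its aspects add up to at most $-2$, with equality only if it is refined (\cite{EH86,EH87}).

\item[(L2)] Adjusted numbers are non-negative on pointed rational curves, on general pointed curves, and on irreducible one-pointed curves of arithmetic genus one (\cite{EH87}). By specialization the same holds at the general point of $\Delta_0\subset\Mb_{h,1}$. On a general curve with one or two marked points, the scheme of series with prescribed ramification has the expected dimension, and is smooth where the ramification is exactly the prescribed one (\cite{COP}). When finite, it is counted by Schubert calculus. In particular, for a partition $\mu$, the locus $W^\mu(C)$ of line bundles carrying a series of type at least $\mu$ has dimension $h-|\mu|$, and consists of $f^\mu$ points if $|\mu|=h$.

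\item[(L3)] The locus in $\M_{h,1}$ where some series has $\rho(l,p)\leq-2$ has codimension at least two. The closure of a divisor on which some series has $\rho(l,p)=-1$, called a \emph{pointed Brill--Noether divisor}, has class in the span of $\W_h,\V_h$ (\cite{EH89}; see \cite[\S2]{FT}).

\item[(L4)] Limit $\g^r_d$'s form a space $\G$, proper over the moduli of curves of compact type, whose components have dimension at least $3g-3+\rho$. Over a stratum, its refined locus is the union of the products of the relative schemes of aspects (\cite[Thm.~3.3]{EH86}, \cite{LO}). Hence, where such a product is smooth of the expected dimension, $\G$ is smooth and transverse to the stratum. This holds for any $\rho$, and also with Schubert conditions at smooth points.
\end{enumerate}

Let $\Sigma\subset\Mb_g$ be the locus of curves formed by a two-pointed curve $F$ of genus $g-4$ and two tails of genus $2$, attached at Weierstrass points of the tails.

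\begin{lem}\label{monodromy}
The fiber of $\G$ over a general point of $\Sigma$ is finite and non-empty. Its points are smooth points of one irreducible component of $\G$.
\end{lem}

\begin{proof}
On each tail the aspect is the unique series of type $(2,1)$, and on $F$ the adjusted number is $0$. So (L2) and (L4) give finiteness and smoothness. We show that the monodromy over $\M_{g-4,2}$ is transitive on the aspects on $F$.

Specialize $F$ to a general chain of elliptic curves. The series remain reduced, and correspond to the standard tableaux of shape $(2,1)^\vee/(2,1)$ (\cite{CLPT}). Any two tableaux are related by exchanges of entries $k,k+1$ whose contents differ by some $m\geq2$. Smooth the node between the components $k$ and $k+1$. On the resulting curve $(C,p,q)$ of genus $2$, the two tableaux correspond to the two solutions of $x-x'\sim m(p-q)$.

To exchange these, take for $C$ the line with cusps at $u_1,u_2$, and $p=0$, $q=\infty$. The equations become
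\[
xx'=u_1u_2,\qquad (m+1)x+(m-1)x'=m(u_1+u_2).
\]
The discriminant $m^2(u_1+u_2)^2-4(m^2-1)u_1u_2$ is not a square. Thus a loop exchanges the two reduced solutions, and so does a nearby loop of smooth curves.
\end{proof}

\section{Test surfaces}

Let $Y$ be the closure of any component of $\M^r_{g,d}$. Its cohomology class is tautological: for $g\geq7$ this holds for all of $H^4(\Mb_g)$, and for $g=6$ the only component is the trigonal locus (\cite{Ed92}, \cite[\S1]{T}).

\smallskip
\noindent(S1) Map $\Mb_{h,1}\times\Mb_{h',1}$ to $\Mb_g$ by attaching both curves to a fixed general two-pointed curve $F$ of genus $g-h-h'$. We omit $F$ if $h+h'=g$. A component of the preimage of $Y$ has codimension at most two. Either it is pulled back from one factor, in codimension two, or both its projections have codimension at most one. In the second case (L1)--(L3) show that it is a product of two pointed Brill--Noether divisors.

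Thus the mixed parts of $Y$ lie in the tensor products of the spans of the classes $\W,\V$. Restrict them to $\Mb_{k,1}\times\Mb_{k',1}$ with $k,k'\in\{2,3\}$. The result does not depend on $F\in\Mb_{g-k-k',2}$. Hence there is a single bracket such that all mixed parts of $Y$ are $\br{\Phi_h\otimes\Phi_{g-h}}$, and the cohomology class of $Y$ has the form \eqref{class}.

The pointed Brill--Noether divisors in genus $3$ are $\W_3$ and $\W_3+\V_3$, and both restrict to $\W_2$. So a non-zero bracket has $\br{\x^2}>0$. Taking $h=h'=2$ we conclude:
\begin{equation}\label{contains}
\text{if the bracket of $Y$ is non-zero, then $\Sigma\subset Y$.}
\end{equation}

\smallskip
\noindent(S2) For $1\leq h\leq g-4$, attach general curves of genera $1,1,1,h,g-3-h$ to the curves in $\Mb_{0,5}$. By (L1) and (L2) this surface misses $Y$. Choose the tails away from the last curve. Then $\Phi$ and all $\Phi_k$ vanish, since $\W$ and $\V$ vanish on families of rational curves with fixed tails (\cite{EH87,EH89}). Using $\kappa_2=\psi_k^2=1$, formula \eqref{root} gives
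\[
U(h+3)-3U(h+2)+3U(h+1)-U(h)=U(3)-3U(2)+3U(1)-U(0).
\]
So $U$ is a polynomial of degree at most three. By \eqref{sym},
\begin{equation}\label{cubic}
U(h)=(g-2h)q(h),\quad q(h)=q_0+q_1h+q_2h^2,\quad q_1+gq_2=-\tfrac12\br{\varphi^2}.
\end{equation}

\smallskip
\noindent(S3) Attach a general curve of genus $g-2$ to the curves in $\Mb_{2,1}$. Consider a limit series on a tree-like member. Its aspect on the marked component has a cusp wherever a tail of genus one is attached, so it descends to an integral curve of arithmetic genus $2$. By Riemann--Roch and Clifford's theorem its type is at most $(2,1)$. Hence no tree-like member lies in $Y$. The pull-back of $Y$ is therefore a multiple of that of $\theta_1$, the only other stratum of codimension at most two.

By the relations in $A^2(\Mb_{2,1})$ listed in \cite[\S8]{T}, the pull-backs of $\tau,\eta_1,\theta_1$ are independent, and modulo $\theta_1$
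\begin{gather*}
40\psi^2=\tau+28\eta_1,\qquad 40\kappa_2=3\tau+28\eta_1,\\
40\psi\W_2=-40\W_2^2=\tau+36\eta_1 .
\end{gather*}
Put $Q=\frac12\br{\x^2}+(g-4)\br{\varphi\x}$. Modulo $\theta_1$, formula \eqref{root} becomes
\[
-Q\psi\W_2+U(2)\psi^2+U(1)\eta_1+U(0)\kappa_2+P\tau .
\]
We obtain
\begin{equation}\label{genus2}
7U(0)+10U(1)+7U(2)=9Q,\qquad 3U(0)+U(2)+40P=Q .
\end{equation}

\smallskip
\noindent(S4) This surface is the analogue of the pencils used in \cite{FPo}. Take a K3 surface of genus $g$ with Picard group $\mathbb ZH$, and a general net in $|H|$. The surface is cut out by quadrics and contains no line, so $H$ is $2$-very ample. By \cite[Prop.~2.1]{KST}, the singular members have one node, two nodes, or one cusp. On the net, $\lambda$ and the discriminant have degrees $g+1$ and $6g+18$, and $\kappa_2=12(g-1)$. There are $24(g+1)$ cuspidal curves and $\frac12(6g+18)^2-42(g+1)$ binodal ones (\cite{KP}).

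The net is versal at each cusp. Blowing up these points with weights $(4,6)$ gives a surface mapping to $\Mb_g$. It misses $Y$: a limit of curves in $\M^r_{g,d}$ which is integral carries a torsion-free sheaf of rank one and degree $d$ with $r+1$ sections, and no curve in $|H|$ does (\cite{La}, \cite[Thm.~1.1]{Ba}).

Each exceptional curve is a copy of $\Mb_{1,1}$ with self-intersection $-1/24$, and their sum is $\delta_1$. The classes $\lambda+\delta_1$ and $\delta_0+12\delta_1$ are pulled back from the net, so $\Phi$ is $2\varphi$ times the class of a line. The dualizing sheaf of the net pulls back to $\omega$ twisted by the divisors of elliptic tails, each of which has cube $1/24$. It follows that $\kappa_2=11g-13$, $\tau=60(g+1)$ and $\eta_1=-(g+1)$. Hence
\begin{equation}\label{net}
2\br{\varphi^2}+(11g-13)U(0)+(g+1)\big(60P-U(1)\big)=0 .
\end{equation}

\smallskip
\noindent(S5) Let $i+j=g-1$ with $1\leq i\leq j$. Let $S_i$ be the surface $\Mb_{1,2}$ with general curves $C_1,C_2$ of genera $i,j$ attached at the marked points $p_1,p_2$. On $S_i$ the two cotangent classes are equal to one class $\psi$, and $\psi^2=\kappa_2=1/24$, $\tau=0$, $\theta_i=1/2$. The other classes $\theta_k$ vanish. Choose the tails away from $C_2$. Then $\Phi=\Phi_{i+1}=-\chi\psi$ with $\chi=\phi(i)+\phi(i+1)-\phi(1)$, and \eqref{root} gives
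\[
24\,Y\cdot S_i=\tfrac12\br{\chi^2}+(g-2i-2)\br{\varphi\chi}+U(0)-U(1)-U(i)+U(i+1)+12c_i .
\]
Put $w=ij$ and $\varepsilon=\x-4\y$. Then $\chi+(g-2i-2)\varphi=(g-2)\varphi+w\varepsilon$, and \eqref{cubic} yields
\begin{equation}\label{bridge}
24\,Y\cdot S_i=\tfrac12w^2\br{\varepsilon^2}+w\big((g-2)\br{\varphi\varepsilon}+2\br{\varphi^2}+6q_2\big)+12c_i .
\end{equation}
The left-hand side is computed in \S\ref{bridges}.

\section{Non-singularity and irreducibility}

\begin{lem}\label{unique}
The relations \eqref{cubic}, \eqref{genus2} and \eqref{net} determine $U$ and $P$ from the bracket.
\end{lem}

\begin{proof}
For the zero bracket, the solutions of \eqref{cubic} and \eqref{genus2} are the multiples of
\[
U(h)=(g-2h)\big((g-2h)^2-(g-2)^2-7\big),\qquad P=-\tfrac1{10}(g+1)(2g-5).
\]
On this solution the left-hand side of \eqref{net} is $8(g-2)(4g^2-12g-1)\neq0$.
\end{proof}

\begin{prop}\label{irred}
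The locus $\M^r_{g,d}$ is irreducible, and $\G$ is finite and reduced over a dense open subset of it. Its class in $A^2(\M_g)$ is a combination of $\lambda^2$ and $\kappa_2$.
\end{prop}

\begin{proof}
Suppose that a component $Y$ has zero bracket. By Lemma \ref{unique} its class is a combination of the $\theta_i$. These strata are contracted by the map to the Satake compactification, so $\lambda^{3g-5}\cdot Y=0$. This contradicts Torelli's theorem, since $Y$ meets $\M_g$. By \eqref{contains}, every component thus contains $\Sigma$, and Lemma \ref{monodromy} gives the first assertion.

For the second, we use the method of \cite{Fa}. Remove a subset of codimension three from $\M_g$. On the $d$-fold power of the universal curve, the locus $h^0(x_1+\dots+x_d)\geq r+1$ now has the expected dimension, so Porteous' formula gives its class. Multiply by $(\sum\omega_i)^r$, which is a power of a relatively ample class, and push forward. The result is tautological, and it is a positive multiple of $[\M^r_{g,d}]$.
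\end{proof}

Let $Z$ be the closure in $\Mb_g$ of the push-forward of $[\G]$ over this open subset. To identify its multiplicity we use Lazarsfeld's bundles (\cite{La}) on a K3 surface whose polarization has only one decomposition, in the manner of \cite{AHK}.

\begin{lem}\label{degree}
One has $Z=e\,[\Mb^r_{g,d}]$.
\end{lem}

\begin{proof}
For $r=1$ the general curve of the locus has only one pencil of degree $d$ (\cite{AC81}). Let $r\geq2$. It suffices to find a smooth curve $C$ such that $G^r_d(C)$ consists of $e$ reduced points, exchanged by Serre duality if $e=2$. Indeed, the same then holds for the nearby curves of the irreducible locus $\M^r_{g,d}$.

Put $s=b-1\geq r$. By \cite{Mo} there is a K3 surface with Picard group $\mathbb ZL\oplus\mathbb ZM$, where
\[
L^2=2r-2,\qquad L\cdot M=rs,\qquad M^2=2s-2,
\]
and $H=L+M$ is nef. Then $H^2=2g-2$ and $H\cdot L=d$. Up to sign, a $(-2)$-class is $\Delta=xL-yM$ with $x,y>0$, and $\Delta\cdot(M-L)\geq2x+2y\geq4$. Since $x\,\Delta\cdot L-y\,\Delta\cdot M=-2$, the numbers $\Delta\cdot L$ and $\Delta\cdot M$ are non-zero and have the same sign. So $L$ and $M$ are ample.

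Let $H=D+D'$ with $D,D'$ effective and non-zero. We may assume $D=xL-yM$ with $x\geq1$, and then $y\geq0$. Now $D\cdot L>0$ gives $x>2y$, and $D'\cdot M>0$ gives $y+1>x-1$. Hence $D=L$. In particular all curves in $|L|$ and $|M|$ are integral, and both systems are free. Let $C\in|H|$ be smooth.

Call a torsion-free sheaf \emph{positive} if it is generated by its sections outside a finite set and has $H^2=0$. Its non-zero torsion-free quotients are positive and have non-zero effective $c_1$ (\cite{La}).

\emph{Claim.} If $\E$ is positive with Mukai vector $(a',H,b')$, where $a'\geq a$ and $b'\geq b$, then $(a',b')=(a,b)$ and $\E$ contains $M$, up to exchanging $L$ and $M$ when $a=b$.

Since $\chi(\E,\E)\geq6$, there is a non-zero endomorphism of $\E$ of non-maximal rank. Let $\E'$ be the saturation of its image, and $\E''=\E/\E'$. By the uniqueness of the decomposition of $H$, these sheaves are positive and their first Chern classes are $L$ and $M$ in some order. They are simple, since otherwise the same argument would decompose $L$ or $M$. So their Mukai vectors $(r_1,L,s_1)$, $(r_2,M,s_2)$ satisfy $r_1s_1\leq r$ and $r_2s_2\leq s$. As $s_1+s_2>s$, both $s_k$ are positive. Thus
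\[
ab\leq a'b'\leq r+s+r_1s_2+r_2s_1\leq r+s+rs+1=ab .
\]
Equality forces $r_2=s_1=1$, or, if $r=s$, the symmetric case. So one of $\E',\E''$ is the line bundle $M$. If it is $\E''$, then $\E'$ has rank $r\geq2$. The endomorphism is then non-zero on $\E'$, hence a scalar there, and the extension splits. This proves the claim.

Let $N\in W^r_d(C)$. Apply the claim to the Lazarsfeld--Mukai bundle of the base-point-free part of $N$. We find that $N$ is free with $h^0(N)=a$, and that there is a non-zero map $M|_C\to K_C\otimes N^{-1}$. Comparing degrees gives $N=L|_C$, or possibly $N=M|_C$ if $a=b$. Conversely these bundles lie in $W^r_d(C)$.

Finally let $\mathcal F$ be the dual of the kernel of $H^0(L)\otimes\mathcal O\to L$. It contains neither $L$ nor $M$, because $H^1(-2L)=H^1(-H)=0$. By the claim, every extension of $M$ by $\mathcal F$ splits, so $H^1(\mathcal F^\vee\otimes M)=0$. Hence $H^0(L)\otimes H^0(M)\to H^0(K_C)$ is onto, and the points are reduced. If $a=b$ they are distinct, since $\binom{a+1}2<g$.
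\end{proof}

\section{Elliptic bridges}\label{bridges}

\begin{prop}\label{excess}
One has $Z\cdot S_i=-\Gamma_i/24$.
\end{prop}

The proof occupies this section. Its form was suggested by the greatest common divisors that occur in genus-one intersections of double ramification cycles, as in work of Blomme. That theory is not used.

\subsection{Aligned vanishing orders}
Let $l$ be a $\g^r_d$ on $(C,p)$. Call a vanishing order $k$ at $p$ \emph{isolated} if $k+1$ is not a vanishing order. In a local coordinate $y$ and a local trivialization, every section of order $k$ is then a multiple of
\[
y^k(1+\gamma_ky+\cdots)
\]
with the same $\gamma_k$. A set $J$ of isolated orders is \emph{aligned} if $\gamma_k=u+kv$ on $J$ for some $u,v$. A change of trivialization changes only $u$. Under a change of coordinate $\tilde y=f(y)$ we have $v=f'\tilde v+f''/2f'$. So the notion is intrinsic.

\begin{lem}\label{aligned}
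If $(C,p)$ is general of genus $h\geq1$ and $J$ is aligned, then $|J|\leq\rho(l,p)+2$.
\end{lem}

\begin{proof}
The elements of $J$ correspond to distinct values among the entries of the type $\mu$. If $h=1$, then $\mu_1\leq1$ and $\mu_2\leq0$, so at least $|J|-2$ entries are negative, and the bound follows.

Let $h\geq2$ and suppose that the bound fails. Fix a general $C$. There are a smooth complete curve $T$, a finite map $p\colon T\to C$ and a family of series $l_t$, whose general member has an aligned set $J$ with $|J|\geq\rho(l_t,p(t))+3$. Locally, $u$, $v$ and the $\gamma_k$ are meromorphic functions on $T$.

Suppose that $v$ has a pole at $t_0$. Then $\gamma_k$ has a pole for all $k\in J$ with at most one exception. For each such $k$, the space of sections of order at least $k$ specializes to a space of sections of order at least $k+1$. So $\dim l_t(-(k+1)p(t))$ jumps at $t_0$. The total ramification increases by at least $|J|-1$, whence $\rho(l_{t_0},p(t_0))\leq-2$. This contradicts (L3).

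So $v$ has no poles. The average of $2v$ over the fibers of $p$ is then a holomorphic affine connection on $C$. This is impossible, since $\deg K_C\neq0$.
\end{proof}

\subsection{Abel's theorem}
The curves of $S_i$ for which $p_1,p_2$ lie on one rational tail of the bridge are not in $\Mb^r_{g,d}$, by (L1) and (L2). Let $C_0=C_1\cup E_0\cup C_2$ be any other curve of $S_i$. The dualizing sheaf is trivial on the deformations $E$ of $E_0$. Integrating a generator gives coordinates $z_1,z_2$ on disjoint discs of fixed radius around $p_1,p_2\in E$. Let $y_k$ be a coordinate at $p_k$ on the deformations of $C_k$. The deformations of $C_0$ are obtained by plumbing, with equations $y_kz_k=t_k$.

We also need a variant in which $E$ is fixed and smooth, and $C_2$ is replaced by points $x_1,\dots,x_{j+r}\in E$ close to $p_2$. For a partition $\nu$ with at most $a$ parts and $|\nu|\leq j$, we say that a series $(L,V)$ \emph{satisfies $\nu$} if
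\[
\dim V(-x_1-\dots-x_{n_l})\geq l,\qquad n_l=j+a-l-\nu_{a+1-l}\qquad(1\leq l\leq a).
\]
When all $x_s$ equal $p_2$, this is the condition imposed by an aspect of type $\nu$ on $C_2$.

\begin{lem}\label{abel}
Consider an arc of smooth curves with a $\g^r_d$ tending to $C_0$; or, in the variant, an arc of smooth curves with a $\g^r_d$ satisfying $\nu$, tending to $C_1\cup E$, with $x_s\to p_2$. Let $l_1$ be the limit aspect on $C_1$. There is a set $J$ of isolated orders of $l_1$ with $|J|\geq\rho(l_1,p_1)+3$ such that, for $k'<k$ in $J$,
\begin{equation}\label{ab}
\sum_{k'<s\leq k}(x_s-p_1)=\epsilon_k-\epsilon_{k'}\ \text{ in }\Pic^0(E),\qquad \epsilon_k=t_1\big(\gamma_k+o(1)\big)+O(t_2).
\end{equation}
Here $x_s=p_2$ in the first case, and $t_2=0$ in the second.
\end{lem}

\begin{proof}
After a base change, the series is a vector space over the field of meromorphic germs on the arc. Each tail defines a lattice in it, together with a vanishing flag in the reduction of that lattice. By the Bruhat decomposition there is a basis $s_1,\dots,s_a$ adapted to both of these data. In the variant, we adapt the basis to the data of $C_1$ and to a flag realizing the condition $\nu$.

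Let $k_l$ be the order at $p_1$ of the limit of $s_l$ on $C_1$. The $k_l$ are distinct, and $k_l$ is the number of zeros of $s_l$ which do not tend to $C_1\setminus p_1$. In the first case let $n_l$ be the number of zeros tending to $C_2\setminus p_2$. Up to order, these numbers are given by the formula above, with $\nu$ the type of the aspect on $C_2$. In both cases the $n_l$ are distinct, and $o_l=k_l-n_l\geq0$ counts the remaining zeros. If $\mu$ is the type of $l_1$, then
\begin{equation}\label{count}
\sum_l(1-o_l)=g+2-|\mu|-|\nu|\geq\rho(l_1,p_1)+3 .
\end{equation}

Let $J_0=\{k_l: o_l=0\}$. For $k=k_l\in J_0$ and a small fixed $\delta$, set
\[
\epsilon_k=\frac{t_1}{2\pi\sqrt{-1}}\oint_{|y_1|=\delta}\frac{d\log s_l}{y_1}+\frac{t_2}{2\pi\sqrt{-1}}\oint_{|y_2|=\delta}\frac{d\log s_l}{y_2},
\]
using a trivialization along each circle. The integrals converge along the arc, so $\epsilon_k$ has the stated form. The part of the curve between the circles is $E$ minus small discs. If $o_l=o_{l'}=0$, the function $s_l/s_{l'}$ has no zeros or poles there, apart from the prescribed ones in the variant. Integrate $z\,d\log(s_l/s_{l'})$ over the boundary of a fundamental domain with the discs removed, as in the proof of Abel's theorem. Since $z_k=t_k/y_k$, this gives \eqref{ab} on $J_0$.

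As $p_2-p_1$ stays away from zero, $J_0$ contains no two consecutive integers. Suppose that $k\in J_0$ is not isolated, say $k_l=k+1$. Then $o_l\neq0$. Also $o_l\neq1$, because the $n_l$ are distinct. So this index $l$ cancels the contribution of $k$ to \eqref{count}. The set $J$ of isolated elements of $J_0$ therefore has the required size.
\end{proof}

For $m\geq2$, let $T_m\subset\Mb_{1,2}$ be the closure of the curve where $p_1-p_2$ has order $m$. Passing to the limit in \eqref{ab} shows that $S_i$ meets $\Mb^r_{g,d}$ only inside finitely many $T_m$. (The one curve of $S_i$ which is not tree-like lies on $T_2$.)

We claim that, near each point of $S_i$,
\begin{equation}\label{inclusion}
\Mb^r_{g,d}\cap\{t_2=0\}\subset\{t_1=0\}.
\end{equation}
Otherwise the strict transform of $\Mb^r_{g,d}$ in the blow-up of $t_1=t_2=0$ contains the point $t_2/t_1=0$ over $C_0$. So there is an arc as in Lemma \ref{abel} with $t_2/t_1\to0$. Let $(u_k)_{k\in J}$ be integers with $\sum u_k=\sum ku_k=0$. By \eqref{ab}, $\sum u_k\epsilon_k$ is a period of $E$. It tends to zero, while non-zero periods are bounded away from zero, because $z_1$ is a coordinate on a disc of fixed radius. So it vanishes. Dividing by $t_1$ gives $\sum u_k\gamma_k=0$. Thus $J$ is aligned, contrary to Lemma \ref{aligned}.

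By \eqref{inclusion}, the restriction of $Z$ to $t_2=0$ is, near $S_i$, a cycle
\[
\sum_mN_m\,[\Mb_{i,1}\times T_m\times\Mb_{j,1}].
\]
It lies inside $t_1=0$, whose normal bundle restricts to $-\psi$ on $S_i$. Hence
\begin{equation}\label{sum}
Z\cdot S_i=-\sum_mN_m\,\psi\cdot T_m .
\end{equation}

\subsection{Multiplicities}

\begin{lem}\label{mult}
One has $N_m=\sum f^\mu f^\nu$, summed over those pairs in the definition of $\Gamma_i$ for which $m$ divides $\gcd(\nu^\vee/\mu)$.
\end{lem}

\begin{proof}
Let $C_0=C_1\cup E\cup C_2$ be a general point of $T_m$.

\emph{Step 1: raising the degree.} Fix a divisor $D$ of large degree on $E\setminus\{p_1,p_2\}$, and extend it over the deformation space. Consider the proper scheme of pairs $(L,V)$, where $L$ has total degree $d+\deg D$ and degree $0$ on the tails, and $V\subset H^0(L)$ has dimension $a$. Let $G$ be the closure of its part over the smooth curves. Let $c_{\rm top}$ be the localized top Chern class of the evaluation map $V\to L|_D$, and let $\pi$ denote projection to the base. Then
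\[
Z=\pi_*(c_{\rm top}\cap[G])
\]
near $C_0$. Indeed, this holds over $\M_g$ by Proposition \ref{irred}. The right-hand side is supported on curves with a limit $\g^r_d$, and by (L2) and (L3) the singular ones have codimension at least three.

In the same way, over the deformations of $(C_1\cup E,x_1,\dots,x_{j+r})$, let $G_\nu$ be the closure of the locus of pairs satisfying $\nu$ on smooth curves. Let $G_\nu^\circ$ be its analogue with all $x_s$ equal. Let $\Omega_{\mu\nu}$ be the locus of pairs on $E$ which satisfy $\nu$ and have vanishing orders at least $n'_l=i+l-1-\mu_l$ at $p_1$. We have
\begin{gather}
[G]\cdot\{t_2=0\}=\sum_{|\nu|\leq j}[W^\nu(C_2)\times G^\circ_\nu],\qquad [G_\nu]\cdot\{x_1=\dots=x_{j+r}\}=[G^\circ_\nu],\label{sp1}\\
[G_\nu]\cdot\{t_1=0\}=\sum_{|\mu|\leq i}[W^\mu(C_1)\times\Omega_{\mu\nu}],\label{sp2}
\end{gather}
where $\mu,\nu$ run over partitions with at most $a$ parts.

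To see this, take the non-negative parts of the types of the aspects on the tails. By compatibility at the nodes, each fiber of $G$, $G_\nu$ or $G^\circ_\nu$ lies in a union of products of the loci $W^\mu$, $W^\nu$ with the complementary Schubert conditions. These conditions involve jets of bounded order, which are independent since $\deg D$ is large. By (L2), no fiber has more than the generic dimension. So the intersections are proper, and each of their components dominates its base. At a general point of a component the limit series is unique and refined, and the multiplicity is one by (L2) and (L4).

\emph{Step 2: moving the slice.} Fix $(C_1,p_1)$ and $(E,p_1)$. The remaining coordinates are $t_1,x_1,\dots,x_{j+r}$, where $x_s$ is measured by $z_2$. Put $X_k=x_1+\dots+x_k$. Let $\Sigma_\nu$ be the image in this germ of the zero locus of the evaluation map on $G_\nu$. It supports $Z_\nu=\pi_*(c_{\rm top}\cap[G_\nu])$.

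First let $t_1=0$. A $\g^r_d$ on $E$ in $\Omega_{\mu\nu}$ has, for each $l$, a section vanishing on the divisor $D_l=n'_lp_1+x_1+\dots+x_{n_l}$. We have
\[
\deg D_l=d-1+\nu^\vee_l-\mu_l,\qquad \sum_l(\nu^\vee_l-\mu_l)=g+2-|\mu|-|\nu|\geq3 .
\]
So at least three of the $D_l$ have degree $d$. Call these indices \emph{special}. The special $D_l$ are linearly equivalent. This means that their $n_l$ are congruent modulo $m$ and that their $X_{n_l}$ are equal.

Next take an arc in $\Sigma_\nu$ not contained in $t_1=0$. By \eqref{ab}, the function $k\mapsto X_k-t_1\gamma_k$ is constant on $J$ at the tangent direction of the arc.

It follows in both cases that a vector of the tangent cone of $\Sigma_\nu$ with $t_1=0$ has three equal $X_k$. So the cone meets a general plane $\Pi\subset\{t_1=0\}$ only at the origin. The same is true for the plane $\Pi_0=\{x_1=\dots=x_{j+r}\}$, on which $X_k=kx_1$. Indeed, a vector of the cone in $\Pi_0$ with $t_1\neq0$ would make $J$ aligned, contrary to Lemma \ref{aligned}. Thus $Z_\nu$ is a cycle of codimension two, and
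\[
Z_\nu\cdot\Pi_0=\operatorname{mult}_0Z_\nu=Z_\nu\cdot\Pi .
\]
The evaluation map does not involve the factors $W^\nu(C_2)$ and $W^\mu(C_1)$. So the terms of \eqref{sp1} and \eqref{sp2} in which these have positive dimension contribute zero. We obtain
\[
N_m=\sum_{|\nu|=j}f^\nu\,Z_\nu\cdot\Pi_0=\sum_{|\mu|=i,\ |\nu|=j}f^\mu f^\nu\ \pi_*\big(c_{\rm top}\cap[\Omega_{\mu\nu}]\big)\cdot\Pi .
\]

\emph{Step 3: the count on $E$.} If $\mu\not\subset\nu^\vee$, there are at least four special indices. The push-forward is then supported in codimension three in the space of the $x_s$, and vanishes. If $\mu\subset\nu^\vee$, the special $n_l$ are the contents of the three boxes of $\nu^\vee/\mu$, up to a common constant. The zero locus is thus empty unless $m$ divides $\gcd(\nu^\vee/\mu)$.

Assume that it does. The boxes then lie in distinct rows, and the equality of the three $X_{n_l}$ defines a linear space of codimension two. At a general point of it, the line bundle is $\mathcal O(D_l)$ for special $l$, and for every $l$ there is one section $s_l$ vanishing on $D_l$, up to scalars. If $s_l$ had order greater than $n'_l$ at $p_1$, or vanished on $x_1+\dots+x_{n_{l-1}}$, a fourth $X_k$ would equal the special ones. So the $s_l$ are independent, and the two conditions induce opposite flags on their span. In an infinitesimal deformation the flags stay opposite. They split $V$ into lines vanishing on the $D_l$, so the special $D_l$ remain equivalent and the series is determined. Hence the zero scheme maps isomorphically to the linear space near its general point. The contribution of $(\mu,\nu)$ is $f^\mu f^\nu$.
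\end{proof}

\begin{proof}[Proof of Proposition \ref{excess}]
On $T_m$ we have $\psi=\lambda$. The union of the $T_m$ with $m\mid n$ has degree $n^2-1$ over $\Mb_{1,1}$, so $\psi$ has degree $(n^2-1)/24$ on it. Now combine \eqref{sum} with Lemma \ref{mult}.
\end{proof}

\section{The complete formula}

In the two tables below, each quantity on the left equals $A$ times the first entry of its row plus $B$ times the second. As before, $w=i(g-1-i)$.

\begin{thm}\label{main}
Let $\rho(g,r,d)=-2$ and $g\geq6$. In $A^2(\Mb_g)$, the class $e\,[\Mb^r_{g,d}]$ is given by \eqref{class}, with $U(h)=(g-2h)(q_0+q_1h+q_2h^2)$ and
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|c|c}
&A&B\\\hline
\br{\x^2}&16(g-3)(g-5)&16(g-4)(g-5)(g-7)\\
\br{\x\y}&4g(g-5)&4(g+2)(g-5)(g-10)\\
\br{\y^2}&g(g-2)&(g+2)^2(g-14)\\
q_0&-(g+10)&3(g+2)(g+16)\\
q_1&2(16g-15)&-6(20g^2+25g+12)\\
q_2&-4(3g+5)&12(3g^2+25g-4)\\
P&\frac12g(g-2)&-\frac1{10}(g+2)(19g^2-36g+20)\\
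c_i+\frac1{12}\Gamma_i&(12g-20)w-10w^2&6(g+44)w^2-12(5g^2-7g+8)w
\end{array}
\]
\end{thm}

\begin{proof}
By (S1) and Propositions \ref{shape} and \ref{irred}, the Chow class of $Z$ has the form \eqref{class}. By Lemma \ref{degree} it is $e\,[\Mb^r_{g,d}]$.

We compute the bracket from (S1) with $h=h'=3$. The types with adjusted number $-1$ along a divisor of $\M_{3,1}$ are $(3,1)$, $(2,1,1)$ and $(2,2)$. They come from $|3p|$ and $|K|$ at a Weierstrass point, and from the hyperelliptic pencil. The corresponding schemes are generically smooth, and birational to $\W_3$, $\W_3$ and $\W_3+\V_3$. For types $\mu,\nu$ on the two ends, the number of aspects on $F$ is the Schubert number $\sigma_\mu\sigma_\nu\sigma_1^{g-6}$ in the Grassmannian $G(a,a+b)$. By (L4) each limit series counts once. Since $\sigma_{31}+\sigma_{211}+\sigma_{22}=\sigma_1\sigma_{21}$, we find
\[
\br{\x^2}=\sigma_{21}^2\sigma_1^{g-4},\qquad \br{\x\y}=\sigma_{21}\sigma_{22}\sigma_1^{g-5},\qquad \br{\y^2}=\sigma_{22}^2\sigma_1^{g-6}.
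\]
The first three rows now follow from the expansions
\begin{align*}
\sigma_{21}^2&=\sigma_{42}+\sigma_{411}+\sigma_{33}+2\sigma_{321}+\sigma_{222}+\sigma_{3111}+\sigma_{2211},\\
\sigma_{21}\sigma_{22}&=\sigma_{43}+\sigma_{421}+\sigma_{331}+\sigma_{322}+\sigma_{3211}+\sigma_{2221},\\
\sigma_{22}^2&=\sigma_{44}+\sigma_{431}+\sigma_{422}+\sigma_{3311}+\sigma_{3221}+\sigma_{2222},
\end{align*}
and from the hook length formula, in the form
\begin{equation}\label{hook}
\sigma_\mu\sigma_1^{ab-|\mu|}=f^R\,\frac{(ab-|\mu|)!}{(ab)!}\prod_{\square\in\mu}\frac{(a+c(\square))(b-c(\square))}{\operatorname{hook}(\square)},
\end{equation}
where $c(\square)$ is the content. The entries in the statement give
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|c|c}
&A&B\\\hline
\br{\varphi\x}&24(g-5)&-24(g-5)(7g-4)\\
\br{\varphi^2}&12(2g^2-2g+5)&-36(2g^3+10g^2-11g-4)\\
\br{\varphi\varepsilon}&-24(2g+5)&72(2g^2+21g-8)\\
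\br{\varepsilon^2}&240&-144(g+44)\\
Q&8(g-5)(4g-15)&-40(g-4)(g-5)(4g-1)\\
q(1)&19g-60&-81g^2+204g-24\\
q(2)&15(g-10)&-3(g-10)(31g-8)
\end{array}
\]
Substituting, each column satisfies \eqref{cubic}, \eqref{genus2} and \eqref{net}. By Lemma \ref{unique} this identifies $U$ and $P$. The last row of the statement is \eqref{bridge} combined with Proposition \ref{excess}.
\end{proof}

Theorem \ref{intro} follows from Proposition \ref{irred} and Theorem \ref{main}. For $(g,r,d)=(7,2,6)$ we have $A=3/64$ and $B=5/1728$. The bracket takes the values $6,2,0$, and $U(0)=7$, $P=-1$. Moreover $\Gamma_1=\Gamma_2=0$ and $\Gamma_3=12$, so $(c_1,c_2,c_3)=(-10,-6,-4)$. Dividing by $e=2$ gives Theorem 1.

\begin{cor}\label{indep}
In a fixed genus, the classes of the loci $\Mb^r_{g,d}$ with $\rho=-2$ and $d\leq g-1$ span a space of dimension at most two modulo the $\theta_i$. In $A^2(\Mb_g)$, any two or three of them are linearly independent.
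\end{cor}

\begin{proof}
The number $v=(a^2-4)(b^2-4)=(g-2)^2-4(b-a)^2$ distinguishes the loci. We have $Z/A=Z_1+vZ_2-\sum\Gamma_i\theta_i/12A$, where $Z_1,Z_2$ depend only on $g$. Their brackets are not proportional, so $Z_1,Z_2$ are independent modulo the $\theta_i$. This settles the case of two loci.

Three loci exist only if $g\geq22$. Listing the partitions of $8$ with three corners gives
\[
\Gamma_5=(12\sigma_{521}+12\sigma_{32111}+48\sigma_{4211})\,\sigma_1^{g-6}.
\]
By \eqref{hook}, $\Gamma_5/A$ is $v$ times a linear function of $(b-a)^2$, whose slope is a non-zero multiple of $\frac{288}{630}-\frac{432}{448}$. So it has degree exactly two in $v$, and Vandermonde's determinant concludes the proof.
\end{proof}

We do not know whether all the classes in a given genus are independent.

\section{Checks}\label{checks}

The following comparisons are not used in the proofs.

\subsection{Pencils}
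For $g=2k$ and $r=1$ we have $A=2^{k-5}(2k-7)!!/k!$, which is six times the constant $c$ of \cite[\S7]{T}. After substituting $\kappa_1=12\lambda-\delta$, the coefficients of $\lambda^2$, $\kappa_2$, $\delta_{00}$, $\theta_i$ and $\delta_{ij}$ with $i,j\geq2$ found there agree with the first column of Theorem \ref{main}.

\subsection{Genus ten}
The brackets of $\Mb^1_{10,5}$ and $\Mb^2_{10,8}$ take the values $14,5,2$ and $61,20,6$. On a fixed curve of genus $h$ with a moving point, $\Phi_h$ has degree $h(h^2-1)\x-4h(h-1)(h-2)\y$. Take the products of two such curves, of genera $(2,8)$ and $(3,7)$. The first locus has degrees $2016$ and $12096$ on them, and the second has degrees $23184$ and $48384$. These are the four numbers in \cite[\S3]{FT}.

\subsection{The theta-null divisor in genus four}
This comparison tests the term $\Gamma_3$. Pull back $2[\Mb^2_{7,6}]$ to $\Mb_{4,1}$ by attaching a general curve of genus $3$, and push forward to $\Mb_4$. On a non-hyperelliptic curve the relevant type is $(3,2,1)$. It requires both trigonal pencils to ramify at the marked point, so they coincide. There are $12$ ramification points and $f^{(2,1)}=2$ aspects on the tail. We therefore expect $24$ times the theta-null divisor $34\lambda-4\delta_0$, modulo $\delta_1,\delta_2$.

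By \eqref{root}, the push-forward is $816\lambda+(c_3-92)\delta_0$ modulo $\delta_1,\delta_2$. The last row of Theorem \ref{main} contributes $-3$ to $c_3$, and $-\Gamma_3/12$ contributes $-1$. The total is $816\lambda-96\delta_0$, as expected.

\end{document}
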